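\documentclass[12pt,twoside,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{cite}
\usepackage{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Dynamical scaling for inverse power law kernels]{Dynamical scaling for coagulation and collision-induced breakage with inverse power law kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The dynamical scaling hypothesis is proved for Smoluchowski's coagulation equation with kernel $2(xy)^{-\alpha}$, for every $\alpha\in(0,1/2]$: after rescaling, all solutions with the same mass and a finite moment of order $-2\alpha$ converge to the same profile. The convergence has an algebraic rate when the second moment is finite. Existence, uniqueness, and global attractivity of the self-similar profile are also shown in the presence of collision-induced breakage, when the coalescence probability is close to one. The proofs rest on a Riemannian metric on the set of size distributions which is contracted by the coagulation flow.
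\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

The sizes of droplets, aerosol particles, or planetesimals evolve through binary collisions, which end either in a merger or in a breakup. At the mean-field level, the density $f=f(t,x)\ge0$ of particles of volume $x>0$ then obeys the \emph{collision-induced breakage and coagulation equation} \cite{GiLa21,LaWr01,Safr72}
\begin{equation}\label{eq}
\begin{split}
\partial_t f(t,x) &= \frac12\int_0^x E(x-y,y)K(x-y,y)f(t,x-y)f(t,y)\ dy\\
&\quad+\frac12\int_0^\infty\int_0^\infty b(x,y,z)(1-E(y,z))K(y,z)f(t,y)f(t,z)\ dzdy\\
&\quad-f(t,x)\int_0^\infty K(x,y)f(t,y)\ dy\,.
\end{split}
\end{equation}
Two particles of volumes $y$ and $z$ meet at rate $K(y,z)$ and merge with probability $E(y,z)$. Otherwise, their total volume is shared among fragments distributed according to $b(\cdot,y,z)$. Both outcomes preserve the mass $\int xf\,dx$, and the choice $E\equiv1$ gives \emph{Smoluchowski's coagulation equation}.

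Giri and Lauren\c cot \cite{GiLa21} constructed global solutions to \eqref{eq} when coagulation dominates and $K$ is, for small volumes, at most as singular as the \emph{inverse power law kernel}
\begin{equation}\label{Ka}
K_\alpha(x,y):=2(xy)^{-\alpha}\,,\qquad (x,y)\in(0,\infty)^2\,,
\end{equation}
with $\alpha<1/2$. This article is concerned with the behaviour of such solutions for large times. For a kernel which is homogeneous of degree $\lambda<1$, the \emph{dynamical scaling hypothesis} \cite{Leyv03,vDEr88} predicts that
\begin{equation}\label{dsh}
f(t,x)\sim\frac1{s(t)^2}F\left(\frac{x}{s(t)}\right)\quad\text{as } t\to\infty\,,\qquad s(t)=t^{1/(1-\lambda)}\,,
\end{equation}
where the profile $F$ depends on the initial condition only through its mass.

When $E\equiv1$, this conjecture is a theorem for the constant kernel, for which the Laplace transform solves the equation \cite{CMM10,KrPe94,MePe04}. Ca\~nizo and Throm extended it to small bounded perturbations of that kernel with $\lambda=0$ \cite{CaTh21}. Profiles exist for many other kernels \cite{BLL19,EMRR05,FoLa05}, and we refer to \cite{CaMi11,NTV16,Thro19} for partial or perturbative uniqueness results. The work closest to ours is that of Lauren\c cot \cite{Laur18}. He proved that the kernel \eqref{Ka}, which goes back to \cite{ClKa99}, has exactly one profile of each mass, and left open whether this profile is stable. Less is known when $E<1$. A scaling form is proposed and tested numerically in \cite{VVF06} for the constant kernel, and profiles for pure breakage are constructed in \cite{JaGi24}.

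We prove \eqref{dsh} for $K_\alpha$ and all $\alpha\in(0,1/2]$, that is, for all homogeneities $\lambda=-2\alpha\in[-1,0)$. This answers the question raised in \cite{Laur18} throughout the range of singularities considered in \cite{GiLa21}. Neither $\alpha$ nor the distance from the initial condition to the profile has to be small. We then show that \eqref{dsh} persists when breakage occurs with a small probability.

Let us describe the argument for $E\equiv1$. The desingularised Laplace transform $u=u(t,q)$ of an infinitesimal perturbation of a solution $f$ satisfies $\partial_tu=-2G\,Au$. Here $A$ is a fractional integral, and $G(t,q)$ is the transform of $x^{-\alpha}f(t,x)$. The operator $A$ is diagonalised by the Mellin transform and is accretive for suitable power weights. As for the coefficient, $P:=G/G(t,\infty)$ turns out to increase in time along \emph{every} solution, at a logistic rate. With these two facts, we build a quadratic form in $u$ with weight $1/P$ which decays strictly faster than it would for a perturbation of self-similar size. Since this holds along every solution, integration over a segment of initial conditions compares any two solutions.

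Several ingredients have antecedents. The desingularised Laplace transform is the basic tool of \cite{MePe04}, and contraction in weighted Laplace norms is shown in \cite{CLT21} for the solvable kernels. Fractional calculus is applied to power law kernels in \cite{CaMi11}, and Mellin analysis to a linearised coagulation equation in \cite{EsVe10}. The passage from infinitesimal to global contraction is classical for ordinary differential equations \cite{Lewi49}.

\medskip

The main results are stated in Section~\ref{sec2}. Section~\ref{sec3} contains the contraction estimate. In Section~\ref{sec4} we use it to show that only one solution emerges from particles of zero volume, first for $E\equiv1$ and then for $E$ close to one, and we deduce \eqref{dsh}. The required bounds on the Gamma function are proved in the appendix.

\medskip

We now fix the assumptions. From here on,
\begin{equation*}
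\alpha\in(0,1/2]\,,\qquad s(t):=t^{1/(1+2\alpha)}\,.
\end{equation*}
The daughter distribution function is scale invariant:
\begin{subequations}\label{hb}
\begin{equation}
b(z,x,y)=\frac1{x+y}B\left(\frac z{x+y}\right)\mathbf{1}_{(0,x+y)}(z)\,,
\end{equation}
where $B\ge0$ is measurable and
\begin{equation}
\int_0^1rB(r)\ dr=1\,,\qquad \beta:=\int_0^1r^{-2\alpha}B(r)\ dr<\infty\,.
\end{equation}
\end{subequations}
The usual example is $b_\nu$, given by $B(r)=(\nu+2)r^\nu$ with $\nu>2\alpha-1$. The functions $K$ and $E$ are Borel and symmetric, and there are $k_0,k_1>0$ and $E_*\in[0,1)$ such that
\begin{equation}\label{hK}
k_0K_\alpha\le K\le k_1K_\alpha\,,\qquad E_*\le E\le1\,,\qquad \beta_*:=E_*+(1-E_*)\beta<2^{1+2\alpha}\,.
\end{equation}
The last inequality is the strict form of the dominating coagulation condition of \cite{GiLa21}, which is imposed here for all volumes.

\medskip

\noindent\textbf{Notation.} For a measure $g$ on $(0,\infty)$ we write $\langle g,\phi\rangle:=\int\phi\,dg$ and
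\begin{equation*}
M_m(g):=\langle g,x^m\rangle\,,\qquad e_q(x):=1-e^{-qx}\,,\qquad \cL g(q):=\langle g,e_q\rangle\,,\quad q>0\,.
\end{equation*}
For $\kappa>0$, the mass-preserving dilation $R_\kappa$ is defined by $\langle R_\kappa g,\phi\rangle:=\kappa\langle g,\phi(\cdot/\kappa)\rangle$, so that $R_\kappa g(x)=\kappa^2g(\kappa x)$ for densities. We write $g_n\rightharpoonup g$ if $\langle g_n,x^m\phi\rangle\to\langle g,x^m\phi\rangle$ for all $m\in(-2\alpha,1]$ and all bounded continuous $\phi$. For functions of $q>0$, we set
\begin{equation*}
D:=q\partial_q\,,\qquad \|u\|^2:=\int_0^\infty u(q)^2q^{\alpha-3}\ dq\,,
\end{equation*}
and note that
\begin{equation}\label{sc}
\|\cL R_\kappa g\|=\kappa^{\alpha/2}\|\cL g\|\,.
\end{equation}

\section{Main results}\label{sec2}

We work with measures, so that the discrete Smoluchowski equation is included. The mass is normalised to one, as a solution $f$ of mass $\varrho$ may be replaced by $\varrho^{-1}f(t/\varrho)$. A \emph{solution} on an interval $I\subset[0,\infty)$ is thus a family $(f(t))_{t\in I}$ of non-negative measures on $(0,\infty)$ such that $M_1(f)\equiv1$, $M_{-2\alpha}(f)$ is locally bounded on $I$, and
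\begin{equation}\label{wf}
\frac d{dt}\langle f(t),\phi\rangle=\frac12\iint\zeta_\phi(x,y)K(x,y)\,f(t,dx)f(t,dy)
\end{equation}
holds in time-integrated form for all bounded Borel functions $\phi$. Here
\begin{equation*}
\zeta_\phi(x,y):=E(x,y)\phi(x+y)+(1-E(x,y))\int_0^1\phi(r(x+y))B(r)\ dr-\phi(x)-\phi(y)\,.
\end{equation*}
A \emph{profile} is a measure $F$ for which $t\mapsto R_{1/s(t)}F$ is a solution on $(0,\infty)$.

Our first result deals with Smoluchowski's coagulation equation.

\begin{theorem}[Dynamical scaling: $E\equiv1$]\label{th1}
Let $\alpha\in(0,1/2]$, $K=K_\alpha$, and $E\equiv1$. There is a unique profile $F_1$, and every solution $f$ on $[0,\infty)$ satisfies
\begin{equation*}
R_{s(t)}f(t)\rightharpoonup F_1\quad\text{as } t\to\infty\,.
\end{equation*}
If $M_2(f(0))<\infty$, then there is $C>0$ such that
\begin{equation}\label{rate}
\left\|\cL\big(R_{s(t)}f(t)-F_1\big)\right\|\le Cs(t)^{-\alpha/200}\,,\qquad t\ge2\,.
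\end{equation}
\end{theorem}

The profile $F_1$ is the one studied in \cite{Laur18}, and the new assertion is the convergence. Our proof does not use the results of \cite{Laur18}. We next allow for breakage.

\begin{theorem}[Dynamical scaling: $E<1$]\label{th2}
Let $\alpha\in(0,1/2]$ and $K=K_\alpha$, and assume \eqref{hb}. There is $E_0\in(0,1)$, depending only on $\alpha$ and $B$, with the following property. For each constant $E\in[E_0,1]$ there is a unique profile $F_E$. It is absolutely continuous, and every solution $f$ on $[0,\infty)$ satisfies $R_{s(t)}f(t)\rightharpoonup F_E$ as $t\to\infty$.
\end{theorem}

The limit depends only on the behaviour of $K$ and $E$ for large volumes.

\begin{theorem}[Universality]\label{th3}
Let $\alpha\in(0,1/2]$ and assume \eqref{hb} and \eqref{hK}. Assume further that
\begin{equation*}
\frac{K(x,y)}{K_\alpha(x,y)}\to1\quad\text{and}\quad E(x,y)\to E_\infty\in[E_0,1]\quad\text{as }\min\{x,y\}\to\infty\,.
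\end{equation*}
Then every solution $f$ on $[0,\infty)$ sat\-is\-fies $R_{s(t)}f(t)\rightharpoonup F_{E_\infty}$ as $t\to\infty$.
\end{theorem}

In particular, we obtain the large time behaviour of the solutions built in \cite{GiLa21}.

\begin{corollary}
Let $\alpha\in(0,1/2)$ and $b=b_\nu$ with $\nu>2\alpha-1$, and let $K$ and $E$ be as in Theorem~\ref{th3}. Any global mass-conserving weak solution of unit mass given by \cite[Theorem~2.1~(b)]{GiLa21} satisfies
\begin{equation*}
\lim_{t\to\infty}\sup_{y>0}\left|\int_0^{ys(t)}xf(t,x)\ dx-\int_0^yxF_{E_\infty}(x)\ dx\right|=0\,,
\end{equation*}
and $M_m(f(t))\sim M_m(F_{E_\infty})\,t^{(m-1)/(1+2\alpha)}$ for each $m\in(-2\alpha,1]$.
\end{corollary}

\begin{remark}
We make no claim for $\alpha>1/2$, and the exponent in \eqref{rate} is not meant to be optimal. The number $E_0$ comes from a compactness argument and is not explicit. We do not know whether Theorem~\ref{th2} holds for all constants $E$ allowed by \eqref{hK}.
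\end{remark}

\section{Contraction}\label{sec3}

In this section $K=K_\alpha$, $E\equiv1$, and $f$ is a solution on a compact interval $I$. We set
\begin{equation}\label{def}
N:=M_{-\alpha}(f)\,,\qquad G(t,q):=\langle f(t),x^{-\alpha}e_q\rangle\,,\qquad P:=\frac GN\,,\qquad \ell:=\frac{M_0(f)}N\,.
\end{equation}
For a bounded function $u$ on $(0,\infty)$, let
\begin{equation*}
Au(q):=q^\alpha\int_0^\infty u(q\rho)k(\rho)\ d\rho\,,\qquad k(\rho):=\frac{(\rho-1)^{\alpha-1}\mathbf{1}_{(1,\infty)}(\rho)-\rho^{\alpha-1}}{\Gamma(\alpha)}\,.
\end{equation*}
The function $k$ is integrable with zero mean, and $\int_0^\infty e^{-y\rho}k(\rho)\,d\rho=y^{-\alpha}(e^{-y}-1)$. Hence $A\cL g=\cL(x^{-\alpha}g)$ for any finite measure $g$. Since $\zeta_{e_q}(x,y)=-e_q(x)e_q(y)$, the weak formulation \eqref{wf} gives
\begin{equation*}
\partial_t\cL f=-G^2=-(A\cL f)^2\,.
\end{equation*}
The linearised equation is therefore
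\begin{equation}\label{lin}
\partial_tu=-2G\,Au\,.
\end{equation}
Perturbations with zero mass lead to functions in the normed space
\begin{equation*}
\cU:=\left\{u\in C^1((0,\infty))\ :\ \sup_{q>0}\frac{|u(q)|+|Du(q)|}{\min\{1,q^2\}}<\infty\right\}\,.
\end{equation*}
The key estimate of the paper reads as follows.

\begin{proposition}\label{pr1}
Let $u:I\to\cU$ be bounded and solve \eqref{lin} in time-integrated form for each $q>0$. Set
\begin{equation*}
H_0:=\int_0^\infty\frac{u^2}P\,q^{\alpha-3}\ dq\,,\qquad H_1:=\frac1{\ell^2}\int_0^\infty\frac{(Du-u)^2}P\,q^{-\alpha-3}\ dq\,,
\end{equation*}
and $H:=H_0+\alpha^2H_1/400$. Then $H/M_0(f)^{1.01\alpha}$ is non-increasing on $I$.
\end{proposition}

For a perturbation of self-similar size, $H$ would be of order $M_0(f)^\alpha$. What matters is thus that $1.01>1$. All decimal numbers in this paper are exact.

We use a dot for the derivative $(2N)^{-1}\partial_t$, so that \eqref{lin} becomes $\dot u=-P\,Au$. We also set $c_*:=20/49$, and begin with the coefficient $P$.

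\begin{lemma}\label{le1}
For $q>0$ and almost every $t\in I$,
\begin{gather}
\dot M_0(f)=-\frac{M_0(f)}{2\ell}\,,\qquad 2\dot\ell\ge1-2^{-\alpha}\,,\label{a1}\\
\dot P\ge\frac{P(1-P)}{2^{1+\alpha}\ell}\,,\label{a2}\\
P\le(c_*q)^\alpha\ell\,,\qquad \frac{(DP)^2}P\le\min\left\{\frac14,DP\right\}\,,\qquad \int_0^\infty DP\,q^{-1-\alpha}\ dq\le2\ell\,.\label{a3}
\end{gather}
\end{lemma}

\begin{proof}
Let $X$ and $Y$ be independent random variables with law $x^{-\alpha}f(t)/N$. Then $P=\EE[e_q(X)]$ and $\ell=\EE[X^\alpha]$, and Jensen's inequality gives $\ell\,\EE[X^{-\alpha}]\ge1$. Since $M_{-2\alpha}(f)$ is bounded, \eqref{wf} extends to $\phi=x^{-\alpha}\varphi$ whenever $|\varphi|\le C(1+x^\alpha)$. For $\bar\varphi:=\EE[\varphi(X)]$ it yields
\begin{equation}\label{rep}
2\dot{\bar\varphi}=\EE\left[(X+Y)^{-\alpha}(\varphi(X+Y)-\bar\varphi)\right]-2\,\EE\left[X^{-\alpha}(\varphi(X)-\bar\varphi)\right]\,.
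\end{equation}

The identity in \eqref{a1} is a restatement of $dM_0(f)/dt=-N^2$. By convexity, $\EE[(X+Y)^{-\alpha}]\le2^{-\alpha}\EE[X^{-\alpha}]$. Hence \eqref{rep} with $\varphi=x^\alpha$ gives
\begin{equation*}
2\dot\ell=-1+\ell\,\EE\left[2X^{-\alpha}-(X+Y)^{-\alpha}\right]\ge1-2^{-\alpha}\,.
\end{equation*}

We next take $\varphi(x)=e^{-qx}$, so that $\bar\varphi=1-P$, and set $p(x,y):=e^{-qx}(1-e^{-qy})$. Since $\varphi(x+y)=\varphi(x)-p(x,y)$, formula \eqref{rep} becomes
\begin{equation*}
2\dot P=\EE\left[\left(2X^{-\alpha}-(X+Y)^{-\alpha}\right)(\varphi(X)-\bar\varphi)\right]+\EE\left[(X+Y)^{-\alpha}p(X,Y)\right]\,.
\end{equation*}
For fixed $y$, both $\varphi$ and $x\mapsto x^{-\alpha}-(x+y)^{-\alpha}$ decrease, so that their covariance is non-negative by Chebyshev's inequality. Moreover, independence shows that
\begin{equation*}
\EE\left[X^{-\alpha}(\varphi(X)-\bar\varphi)\right]=\EE\left[(X^{-\alpha}-Y^{-\alpha})p(X,Y)\right]\,.
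\end{equation*}
Consequently,
\begin{equation}\label{a4}
2\dot P\ge2^{-\alpha}\EE\left[X^{-\alpha}p(X,Y)\right]+\EE\left[J(X,Y)p(X,Y)\right]\,,
\end{equation}
where $J(x,y):=(1-2^{-\alpha})x^{-\alpha}-y^{-\alpha}+(x+y)^{-\alpha}$. Let $x\le y$. Then
\begin{equation*}
J(x,y)\ge(1-2^{-\alpha})(x^{-\alpha}-y^{-\alpha})\ge0\,,\qquad \frac{p(x,y)}{p(y,x)}=\frac{e^{qy}-1}{e^{qx}-1}\ge\frac yx\,.
\end{equation*}
In addition, the concavity inequality $(x+y)^{1-\alpha}\ge2^{-\alpha}(x^{1-\alpha}+y^{1-\alpha})$ gives
\begin{equation*}
yJ(x,y)+xJ(y,x)\ge(1-2^{-\alpha})(y-x)(x^{-\alpha}-y^{-\alpha})\ge0\,.
\end{equation*}
These three facts imply $(Jp)(x,y)+(Jp)(y,x)\ge0$, so that the last term in \eqref{a4} is non-negative. A second use of Chebyshev's inequality gives
\begin{equation*}
\EE\left[X^{-\alpha}p(X,Y)\right]=P\,\EE\left[X^{-\alpha}e^{-qX}\right]\ge P(1-P)\EE[X^{-\alpha}]\ge\frac{P(1-P)}\ell\,,
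\end{equation*}
and \eqref{a2} follows.

It remains to prove \eqref{a3}. The function $(1-e^{-y})^2/y$ is maximal at the positive root $y_0$ of $e^y=1+2y$, where it equals $4y_0/(1+2y_0)^2$. As $e^{5/4}<7/2$, we have $y_0>5/4$, and the maximum is at most $c_*$. Thus $1-e^{-y}\le(1-e^{-y})^{2\alpha}\le(c_*y)^\alpha$, which gives the first bound. Next, $DP=\EE[qXe^{-qX}]\le P$. Since $y^2e^{-y}\le(1-e^{-y})^2$, the Cauchy--Schwarz inequality also gives
\begin{equation*}
\frac{(DP)^2}P\le\EE\left[\frac{(qX)^2e^{-2qX}}{1-e^{-qX}}\right]\le\EE\left[e^{-qX}(1-e^{-qX})\right]\le\frac14\,.
\end{equation*}
Finally, the integral in \eqref{a3} equals $\Gamma(1-\alpha)\ell\le\sqrt\pi\,\ell$.
\end{proof}

We now turn to the operator $A$. The Mellin transform $\tilde u(z):=\int_0^\infty u(q)q^{-z-1}\,dq$ of $u\in\cU$ is defined for $0<\Re z<2$. We shall use Plancherel's identity in the form
\begin{equation}\label{pl}
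\int_0^\infty u\,v\,q^{-\sigma-\sigma'-1}\ dq=\frac1{2\pi}\int_{\mathbb{R}}\Re\left[\overline{\tilde u(\sigma+i\xi)}\,\tilde v(\sigma'+i\xi)\right]d\xi\,.
\end{equation}
The symbol of $A$ is the meromorphic function
\begin{equation}\label{sym}
m(z):=\frac{\Gamma(-\alpha-z)}{\Gamma(-z)}=\frac1{\Gamma(\alpha)}\sum_{n\ge0}\frac{c_n(\alpha)}{n-\alpha-z}\,,\qquad c_n(\alpha):=\prod_{j=1}^n\frac{j-\alpha}j\,,
\end{equation}
the series being the partial fraction expansion of the Beta function. For $\xi\ne0$, we define the even functions
\begin{equation*}
\mu_0(\xi):=\Re m(1-\alpha+i\xi)\,,\qquad \mu_1(\xi):=\Re\left[\left(1+\frac\alpha{i\xi}\right)m(1+i\xi)\right]\,.
\end{equation*}
The following bounds are proved in Lemma~\ref{leap}:
\begin{subequations}\label{g}
\begin{align}
&\mu_1(\xi)\ge0\quad\text{and}\quad|m(1-\alpha/2+i\xi)|\le1\,, && \xi\ne0\,,\label{g1}\\
&\min\{\mu_0(\xi),\mu_1(\xi)\}\ge0.65\,|\xi|^{-1/2}\,, && |\xi|\ge32\,,\label{g2}\\
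&\mu_0(\xi)\ge0.34\,\alpha c_*^\alpha\,, && 0<|\xi|\le32\,.\label{g3}
\end{align}
\end{subequations}

\begin{lemma}\label{le2}
Let $u\in\cU$, and set $\gamma:=(1-\alpha)/\Gamma(\alpha)\in(0,1)$ and $a:=\gamma\int_0^\infty u(q)q^{\alpha-2}\,dq$. Then
\begin{align}
\mathcal{D}_0&:=\int_0^\infty u\,Au\,q^{\alpha-3}\ dq=\frac{a^2}{2\gamma}+\frac1{2\pi}\int_{\mathbb{R}}\mu_0(\xi)|\tilde u(1-\alpha+i\xi)|^2\ d\xi\,,\label{b1}\\
\mathcal{D}_1&:=\int_0^\infty(Du-u)(DAu-Au)\,q^{-\alpha-3}\ dq=\frac1{2\pi}\int_{\mathbb{R}}\xi^2\mu_1(\xi)|\tilde u(1+i\xi)|^2\ d\xi\,,\label{b2}
\end{align}
and
\begin{equation}\label{b3}
\int_0^\infty(Au(q)-aq)^2q^{-\alpha-3}\ dq\le\|u\|^2\,.
\end{equation}
\end{lemma}

\begin{proof}
For $\rho>1$ we have $\Gamma(\alpha)k(\rho)=\sum_{n\ge1}c_n(\alpha)\rho^{\alpha-1-n}$. We remove the term $n=1$ in two ways:
\begin{equation*}
k^\flat(\rho):=k(\rho)-\gamma\rho^{\alpha-2}\mathbf{1}_{(1,\infty)}(\rho)\,,\qquad k^\sharp(\rho):=k(\rho)-\gamma\rho^{\alpha-2}\,.
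\end{equation*}
Termwise integration and \eqref{sym} give the absolutely convergent integrals
\begin{align*}
\int_0^\infty\rho^zk^\flat(\rho)\ d\rho&=m(z)-\frac\gamma{1-\alpha-z}\,, && -\alpha<\Re z<2-\alpha\,,\\
\int_0^\infty\rho^zk^\sharp(\rho)\ d\rho&=m(z)\,, && 1-\alpha<\Re z<2-\alpha\,.
\end{align*}
Let $A^\flat$ and $A^\sharp$ be defined as $A$, with $k^\flat$ and $k^\sharp$ in place of $k$. In the respective strips, $q^{-\alpha}A^\flat$ and $q^{-\alpha}A^\sharp$ multiply the Mellin transform by these two functions. Moreover,
\begin{equation*}
Au(q)=\gamma q\int_q^\infty u(\rho)\rho^{\alpha-2}\ d\rho+A^\flat u(q)=aq+A^\sharp u(q)\,.
\end{equation*}

In the first decomposition, the integral term contributes $a^2/(2\gamma)$ to $\mathcal{D}_0$. As $\gamma/(1-\alpha-z)$ is purely imaginary when $\Re z=1-\alpha$, identity \eqref{b1} follows from \eqref{pl} with $\sigma=\sigma'=1-\alpha$. The second decomposition gives $(D-1)Au=A^\sharp(D-1+\alpha)u$. Since $D$ multiplies the Mellin transform by $z$, identity \eqref{b2} follows from \eqref{pl} with $\sigma=\sigma'=1$. Finally, \eqref{b3} follows from \eqref{g1} and \eqref{pl} with $\sigma=\sigma'=1-\alpha/2$.
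\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr1}]
On $I$, the functions $N$ and $\ell$ are positive and Lipschitz continuous, and $P\ge c\min\{1,q\}$ for some $c>0$ by concavity. The subadditivity of $x^{-\alpha}e_q$ gives $|\partial_tG|\le2N\langle f,x^{-2\alpha}e_q\rangle$, so that $|\partial_tP|\le C\min\{1,q\}$. Also, $|Au|+|DAu|\le C\min\{q,q^\alpha\}$. These bounds justify differentiating \eqref{lin} in $q$, and differentiating $H_0$ and $H_1$ under the integral sign.

By \eqref{a2} and $2^{-1-\alpha}\ge0.7\alpha$, we have $\dot P/P\ge0.7\alpha(1-P)/\ell$. Together with the first bound in \eqref{a3}, this gives
\begin{align}
\dot H_0+\frac{0.505\alpha}\ell H_0&\le-2\mathcal{D}_0+\frac\alpha\ell\int_0^\infty\left(0.7-\frac{0.195}P\right)u^2q^{\alpha-3}\ dq\nonumber\\
&\le-2\mathcal{D}_0+\frac{0.7\alpha}\ell\|u\|^2-\frac{0.195\alpha}{c_*^\alpha\ell^2}\int_0^\infty u^2q^{-3}\ dq\,.\label{c1}
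\end{align}

Next, $w:=Du-u$ solves $\dot w=-P\,(D-1)Au-(DP)\,Au$. We know that $\dot P\ge0$, and \eqref{a1} and concavity in $\alpha$ give $2\dot\ell\ge(2-\sqrt2)\alpha\ge0.585\alpha$. Hence, by Young's inequality,
\begin{align*}
\dot H_1+\frac{0.505\alpha}\ell H_1&\le-\frac{2\mathcal{D}_1}{\ell^2}-\frac{0.08\alpha}\ell H_1+\frac2{\ell^2}\int_0^\infty\frac{|w|\,(DP)\,|Au|}P\,q^{-\alpha-3}\ dq\\
&\le-\frac{2\mathcal{D}_1}{\ell^2}+\frac{12.5}{\alpha\ell}\int_0^\infty\frac{(DP)^2}P(Au)^2q^{-\alpha-3}\ dq\,.
\end{align*}
Since $(Au)^2\le2a^2q^2+2(Au-aq)^2$, we infer from \eqref{a3} and \eqref{b3} that the last integral is at most $4\ell a^2+\|u\|^2/2$. Therefore,
\begin{equation}\label{c2}
\frac{\alpha^2}{400}\left(\dot H_1+\frac{0.505\alpha}\ell H_1\right)\le-\frac{\alpha^2\mathcal{D}_1}{200\ell^2}+\frac\alpha8a^2+\frac\alpha{64\ell}\|u\|^2\,.
\end{equation}

We add \eqref{c1} and \eqref{c2}. The term $\alpha a^2/8$ is absorbed by the contribution $-a^2/\gamma$ of $-2\mathcal{D}_0$. Set $U_0(\xi):=|\tilde u(1-\alpha+i\xi)|$ and $U_1(\xi):=|\tilde u(1+i\xi)|/\ell$. By \eqref{pl} with $\sigma=1-\alpha$ and $\sigma'=1$,
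\begin{equation*}
\frac{\|u\|^2}\ell\le\frac1{2\pi}\int_{\mathbb{R}}U_0U_1\ d\xi\,.
\end{equation*}
Using \eqref{b1}, \eqref{b2}, and $0.7+1/64<0.72$, we arrive at
\begin{equation}\label{c3}
\dot H+\frac{0.505\alpha}\ell H\le-\frac1{2\pi}\int_{\mathbb{R}}\left[2\mu_0U_0^2-0.72\alpha U_0U_1+\mu_2U_1^2\right]d\xi\,,
\end{equation}
where
\begin{equation*}
\mu_2(\xi):=\frac{0.195\alpha}{c_*^\alpha}+\frac{\alpha^2\xi^2\mu_1(\xi)}{200}\,.
\end{equation*}
The quadratic form in \eqref{c3} is non-negative as soon as $8\mu_0\mu_2\ge(0.72\alpha)^2=0.5184\alpha^2$. If $|\xi|\le32$, then \eqref{g1} and \eqref{g3} give
\begin{equation*}
8\mu_0\mu_2\ge8\times0.34\times0.195\,\alpha^2=0.5304\alpha^2\,.
\end{equation*}
If $|\xi|\ge32$, then \eqref{g2} gives
\begin{equation*}
8\mu_0\mu_2\ge\frac{8\times0.65^2\times32}{200}\,\alpha^2=0.5408\alpha^2\,.
\end{equation*}
Thus $\dot H\le-0.505\alpha H/\ell$, and the claim follows from the first identity in \eqref{a1}.
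\end{proof}

\section{Dynamical scaling}\label{sec4}

Throughout this section we assume \eqref{hb} and \eqref{hK}. Unless stated otherwise, $C$ denotes a positive constant depending only on $\alpha$, $B$, $k_0$, $k_1$, and $E_*$. If $f$ is a solution and $\kappa>0$, then
\begin{equation*}
f^{[\kappa]}(t):=R_\kappa f(\kappa^{1+2\alpha}t)
\end{equation*}
is a solution for the coefficients $\kappa^{2\alpha}K(\kappa x,\kappa y)$ and $E(\kappa x,\kappa y)$. These satisfy \eqref{hK} with the same constants.

When $K=K_\alpha$ and $E$ is constant, we denote by $\cS_E$ the set of solutions on $(0,\infty)$ such that $M_2(f(t))\to0$ as $t\to0$. This set is invariant under $f\mapsto f^{[\kappa]}$. We shall see that it contains all large time limits of rescaled solutions, and that it has only one element when $E$ is close to one.

\subsection{Moment estimates and compactness}

\begin{lemma}\label{le3}
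Let $f$ be a solution on $(0,\infty)$. For $0<t_0<t$ and $q>0$,
\begin{equation}\label{m1}
M_{-2\alpha}(f(t))\le\min\left\{M_{-2\alpha}(f(t_0)),\frac Ct\right\}\,,\qquad M_0(f(t))\le\frac C{s(t)}\,,
\end{equation}
and
\begin{equation}\label{m2}
\cL f(t_0)(q)-\cL f(t)(q)\le Cq^2s(t)\,,\qquad M_2(f(t))\le M_2(f(t_0))+Cs(t)\,.
\end{equation}
For a solution on $[0,\infty)$, one may also take $t_0=0$.
\end{lemma}

\begin{proof}
For $\phi=x^{-2\alpha}$, the inequality of arithmetic and geometric means gives
\begin{equation*}
\zeta_\phi(x,y)\le\beta_*(x+y)^{-2\alpha}-x^{-2\alpha}-y^{-2\alpha}\le-(2-4^{-\alpha}\beta_*)(xy)^{-\alpha}\,.
\end{equation*}
We use \eqref{wf} with $\min\{\phi,n\}$ and let $n\to\infty$ by monotone convergence, the gain terms being bounded by $CM_{-2\alpha}(f)^2$. We obtain
\begin{equation*}
M_{-2\alpha}(f(t))+k_0(2-4^{-\alpha}\beta_*)\int_{t_0}^tM_{-2\alpha}(f(\tau))^2\ d\tau\le M_{-2\alpha}(f(t_0))\,,
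\end{equation*}
which gives the first bound in \eqref{m1}. H\"older's inequality then gives $M_m(f(t))\le Cs(t)^{m-1}$ for $m\in[-2\alpha,1]$.

Since $e_q(rx)\ge re_q(x)$ for $r\in(0,1)$, we have $\zeta_{e_q}(x,y)\ge-e_q(x)e_q(y)\ge-q^2xy$. Thus
\begin{equation*}
\partial_t\cL f\ge-k_1q^2M_{1-\alpha}(f)^2\ge-Cq^2s(t)^{-2\alpha}\,,
\end{equation*}
and integration gives the first bound in \eqref{m2}. The second one follows because $(q-\cL f(q))/q^2$ increases to $M_2(f)/2$ as $q$ decreases to zero.
\end{proof}

In particular, every $f\in\cS_E$ satisfies
\begin{equation}\label{m3}
M_{-2\alpha}(R_{s(t)}f(t))+M_2(R_{s(t)}f(t))\le C\,,\qquad t>0\,.
\end{equation}
We also record some lower bounds, in the notation \eqref{def}. Jensen's inequality for the probability measure $xf(dx)$, the bound $e_1(x)\ge x/(1+x)$, and the concavity of $G$ give
\begin{equation}\label{m4}
M_0(f)\ge\frac1{M_2(f)}\,,\qquad N\ge\frac1{M_2(f)^{1+\alpha}}\,,\qquad G\ge\frac{\min\{1,q\}}{M_2(f)^\alpha(1+M_2(f))}\,.
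\end{equation}

\begin{lemma}\label{le4}
Let $(K_n,E_n)$ satisfy \eqref{hK} uniformly and converge, locally uniformly in $(0,\infty)^2$, to $(K_\alpha,E)$ with $E$ constant. Let $f_n$ be corresponding solutions on $(0,\infty)$ such that
\begin{equation}\label{m5}
\limsup_{n\to\infty}\,[q-\cL f_n(t)(q)]\le Cq^2s(t)\,,\qquad t,q>0\,.
\end{equation}
Then there is $f\in\cS_E$ such that, along a subsequence, $f_n(t)\rightharpoonup f(t)$ for all $t>0$.
\end{lemma}

\begin{proof}
By \eqref{wf} and \eqref{m1}, the $f_n$ are uniformly bounded and uniformly Lipschitz continuous in total variation on each $[t_0,\infty)$, $t_0>0$. A subsequence thus converges vaguely for all $t>0$ to some $f(t)$. The bound \eqref{m1} controls small volumes. Large volumes are controlled by \eqref{m5}, since
\begin{equation*}
\int_{[2/q,\infty)}x\,f_n(t,dx)\le\frac2q\,[q-\cL f_n(t)(q)]\,.
\end{equation*}
Hence $f_n(t)\rightharpoonup f(t)$. We may then pass to the limit in \eqref{wf} for bounded continuous $\phi$. The result is an identity between finite measures, so that it extends to bounded Borel $\phi$. Finally, \eqref{m5} gives $M_2(f(t))\le2Cs(t)$.
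\end{proof}

For $K=K_\alpha$ and constant $E$, the same argument produces a solution on $[0,\infty)$ from any non-negative measure $f^{in}$ of unit mass with $M_{-2\alpha}(f^{in})<\infty$. Indeed, with the kernel $\min\{K_\alpha,n\}$, equation \eqref{eq} is a differential equation in the Banach space of measures with weight $x^{-2\alpha}+x$. It preserves positivity and mass, and $M_{-2\alpha}$ does not increase, so that its solution $f_n$ is global. As in Lemma~\ref{le3}, $\cL f^{in}-\cL f_n(t)\le C(f^{in})q^2t$. The proof of Lemma~\ref{le4} then applies up to $t=0$.

\subsection{Differences of solutions}

From now on, and until Section~\ref{sec4.5}, $K=K_\alpha$ and $E$ is constant. We write
\begin{equation*}
\cF\phi(x):=E\phi(x)+(1-E)\int_0^1\phi(rx)B(r)\ dr\,.
\end{equation*}
Differences of solutions will be tested against holomorphic functions. Let $\Sigma:=\{x\in\mathbb{C}\setminus\{0\}:|\arg x|<\pi/4\}$ and $\omega(x):=|x|^{-3\alpha/2}+|x|^2\ge1$. We call $\phi$ \emph{admissible} if it is holomorphic in $\Sigma$ with $|\phi|\le\omega$, and set
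\begin{equation*}
[h]:=\sup\{|\langle h,\phi\rangle|\ :\ \phi\text{ admissible}\}\le\langle|h|,\omega\rangle\,.
\end{equation*}
For $j\in\{0,1,2\}$ and $x\in\Sigma$, we have $|D^je_q(x)|\le C$ and $|D^je_q(x)-qx|\le Cq^2|x|^2$. Therefore, if $M_1(h)=0$, then
\begin{equation}\label{d1}
|D^j\cL h(q)|\le C[h]\min\{1,q^2\}\,,\qquad j\in\{0,1,2\}\,.
\end{equation}

\begin{lemma}\label{le5}
Let $f$ and $g$ be solutions on $I=[t_0,t_1]$ with $M_{-2\alpha}+M_2\le\cM$, and set $h:=f-g$. Given $t\in I$ and an admissible $\phi$, define for $\tau\in[t_0,t)$
\begin{align*}
\phi_\tau(x)&:=\phi(x)\exp\left(-x^{-\alpha}\int_\tau^tM_{-\alpha}((f+g)(t'))\ dt'\right)\,,\\
\chi_\tau(x)&:=x^{-\alpha}\int\left[\cF\phi_\tau(x+y)-\phi_\tau(y)\right]y^{-\alpha}\,(f+g)(\tau,dy)\,.
\end{align*}
Then
\begin{equation}\label{d2}
\langle h(t),\phi\rangle=\langle h(t_0),\phi_{t_0}\rangle+\int_{t_0}^t\langle h(\tau),\chi_\tau\rangle\ d\tau\,.
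\end{equation}
Moreover, $\chi_\tau$ is holomorphic in $\Sigma$, and there is $C_1=C_1(\cM,I)$ such that
\begin{equation}\label{d3}
|\chi_\tau(x)|\le C_1(t-\tau)^{-1/2}|x|^{-\alpha}(1+|x|^2)\,,\qquad [h(t)]\le C_1[h(t_0)]\,.
\end{equation}
\end{lemma}

\begin{proof}
Owing to the moment bounds, \eqref{wf} holds for all Borel functions $\varphi$ with $|\varphi|\le C(x^{-\alpha}+x^2)$, and $h$ is Lipschitz continuous in total variation with that weight. By symmetry,
\begin{equation}\label{d4}
\frac d{dt}\langle h,\varphi\rangle=\iint(xy)^{-\alpha}\left[\cF\varphi(x+y)-\varphi(x)-\varphi(y)\right]h(dx)\,(f+g)(dy)\,.
\end{equation}
With the time-dependent test function $\phi_\tau$, the term $-\varphi(x)$ is cancelled, and we get $d\langle h(\tau),\phi_\tau\rangle/d\tau=\langle h(\tau),\chi_\tau\rangle$ for $\tau<t$.

In $\Sigma$ we have $\Re x^{-\alpha}\ge|x|^{-\alpha}/2$. By \eqref{m4} there is thus $c(\cM)>0$ such that
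\begin{equation}\label{d5}
|\phi_\tau(x)|\le\omega(x)e^{-c(\cM)(t-\tau)|x|^{-\alpha}}\le C(\cM,I)(t-\tau)^{-1/2}\left(|x|^{-\alpha}+|x|^2\right)\,.
\end{equation}
Since $y\le|x+y|\le|x|+y$ for $x\in\Sigma$ and $y>0$, the bound on $\chi_\tau$ follows from \eqref{hb} and \eqref{d5}. The bound on $M_{-2\alpha}$ ensures that $\langle h(\tau),\phi_\tau\rangle\to\langle h(t),\phi\rangle$ as $\tau\to t$, whence \eqref{d2}. Taking the supremum over $\phi$, we find
\begin{equation*}
[h(t)]\le[h(t_0)]+C(\cM,I)\int_{t_0}^t(t-\tau)^{-1/2}[h(\tau)]\ d\tau\,.
\end{equation*}
As $[h]$ is bounded on $I$, the singular Gronwall lemma completes the proof.
\end{proof}

\begin{lemma}\label{le6}
Let $E_n\to1$, and let $f_n$ and $g_n$ be solutions with $E=E_n$ on a compact interval $I$, with $M_{-2\alpha}+M_2$ uniformly bounded. Let $f$ be a solution with $E=1$, and define $G$ by \eqref{def}. Assume that $\cL(x^{-\alpha}f_n)$ and $\cL(x^{-\alpha}g_n)$ converge pointwise to $G$. Let $h_n$ be a constant multiple of $f_n-g_n$, with $[h_n(t)]$ bounded uniformly in $n$ and $t\in I$.

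Then, along a subsequence, $u_n:=\cL h_n$ and $Du_n$ converge pointwise to $u$ and $Du$, where $u:I\to\cU$ is a bounded solution to \eqref{lin}.
\end{lemma}

\begin{proof}
We take $\varphi=e_q$ in \eqref{d4}. Since $|\cF e_q-e_q|\le C(1-E_n)$ in $\Sigma$, the breakage term is the pairing of $h_n$ with a holomorphic function of order $(1-E_n)|x|^{-\alpha}$. Hence
\begin{equation*}
\partial_tu_n=-\cL\big(x^{-\alpha}(f_n+g_n)\big)\,Au_n+O(1-E_n)\,,
\end{equation*}
uniformly in $(t,q)$. Together with \eqref{d1} and the Arzel\`a--Ascoli theorem, this gives the convergence of a subsequence. We pass to the limit in the time-integrated equation by dominated convergence, as $k$ is integrable.
\end{proof}

\subsection{Uniqueness in $\cS_E$: $E=1$}

\begin{proposition}\label{pr2}
Let $E=1$, and let $f_0$ and $f_1$ be solutions on $[0,\infty)$ whose initial conditions satisfy $M_{-2\alpha}+M_2\le\cM$. Then
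\begin{equation*}
\|\cL(f_1(t)-f_0(t))\|\le C(\cM)\,s(t)^{-0.505\alpha}\,,\qquad t>0\,.
\end{equation*}
\end{proposition}

\begin{proof}
For $\theta\in(0,1)$, let $f_\theta$ be a solution with initial condition $(1-\theta)f_0(0)+\theta f_1(0)$. Fix $t>0$ and $\theta\in[0,1]$, and consider a sequence $\theta_n\to\theta$ in $[0,1]\setminus\{\theta\}$. By Lemmas~\ref{le3} and~\ref{le5}, the quotients
\begin{equation*}
h_n:=\frac{f_{\theta_n}-f_\theta}{\theta_n-\theta}
\end{equation*}
are bounded for $[\,\cdot\,]$, uniformly on $[0,t]$. In particular, $\cL(x^{-\alpha}f_{\theta_n})\to\cL(x^{-\alpha}f_\theta)$. By Lemma~\ref{le6}, a subsequence of $\cL h_n$ converges to a solution $u$ of \eqref{lin} along $f_\theta$, with $u(0)=\cL(f_1(0)-f_0(0))$. Moreover, $\|\cL h_n(t)\|\to\|u(t)\|$ along this subsequence, by \eqref{d1} and dominated convergence.

At time zero, \eqref{m4} and \eqref{d1} bound $H/M_0(f_\theta)^{1.01\alpha}$ by a constant $C(\cM)$ which does not depend on $\theta$. Since $P\le1$, Proposition~\ref{pr1} and \eqref{m1} yield
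\begin{equation*}
\|u(t)\|^2\le H(t)\le C(\cM)M_0(f_\theta(t))^{1.01\alpha}\le C(\cM)s(t)^{-1.01\alpha}\,.
\end{equation*}
The sequence $(\theta_n)$ being arbitrary, we have shown that
\begin{equation*}
\limsup_{\theta'\to\theta}\frac{\|\cL(f_{\theta'}(t)-f_\theta(t))\|}{|\theta'-\theta|}\le C(\cM)s(t)^{-0.505\alpha}\quad\text{for every }\theta\in[0,1]\,.
\end{equation*}
The mean value inequality gives the result.
\end{proof}

\begin{corollary}\label{co1}
The set $\cS_1$ has at most one element.
\end{corollary}

\begin{proof}
Let $f,g\in\cS_1$ and $t>0$. Given $T\ge2$, set $\kappa:=s(t)/s(T)$, so that $f^{[\kappa]}(T)=R_\kappa f(t)$. By \eqref{m3}, Proposition~\ref{pr2} applies to $f^{[\kappa]}(1+\cdot)$ and $g^{[\kappa]}(1+\cdot)$ with $\cM$ independent of $\kappa$. In view of \eqref{sc},
\begin{equation*}
\|\cL(f(t)-g(t))\|\le C\left(\frac{s(T)}{s(t)}\right)^{\alpha/2}s(T-1)^{-0.505\alpha}\,.
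\end{equation*}
The right-hand side vanishes as $T\to\infty$, and $\cL$ is injective.
\end{proof}

\subsection{Uniqueness in $\cS_E$: $E<1$}

The breakage term involves $M_{-\alpha}(h)$, which $H$ does not control. We get around this with the following compactness property.

\begin{lemma}\label{le7}
Let $(h_n)$ be signed measures such that $M_1(h_n)=0$, $[h_n]$ is bounded, and $\cL h_n\to0$ pointwise. Let $(\chi_n)$ be holomorphic in $\Sigma$ and equicontinuous on compact subsets of $\overline\Sigma\setminus\{0\}$, with $|\chi_n(x)|\le|x|^{-\alpha}(1+|x|^2)$. Then $\langle h_n,\chi_n\rangle\to0$.
\end{lemma}

\begin{proof}
The quotients $\chi_n/\omega$ vanish at zero and at infinity, uniformly in $n$. Hence $(\chi_n)$ is relatively compact for the norm $\sup_\Sigma|\chi|/\omega$. It is thus enough to treat a fixed $\chi$ with the same properties, and we are free to approximate $\chi$ in that norm.

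As $\eta\to0$, the functions
\begin{equation*}
\frac{x\,\chi(x)}{(x+\eta)(1+\eta x)^2}
\end{equation*}
approximate $\chi$. They are continuous on $\overline\Sigma\cup\{\infty\}$ and vanish at zero. Now $x\mapsto1/(1+x)$ maps $\overline\Sigma\cup\{\infty\}$ onto a compact convex lens. By Mergelyan's theorem, each of these functions is a uniform limit of linear combinations of
\begin{equation*}
1-(1+x)^{-j}=\frac1{(j-1)!}\int_0^\infty e_q(x)q^{j-1}e^{-q}\ dq\,,\qquad j\ge1\,.
\end{equation*}
For the latter, the claim follows from \eqref{d1} and dominated convergence.
\end{proof}

\begin{proposition}\label{pr3}
There is $E_0\in[E_*,1)$ such that $\cS_E$ has at most one element for each $E\in[E_0,1]$.
\end{proposition}

\begin{proof}
Assume for contradiction that there are $E_n\to1$ and $f_n\ne g_n$ in $\cS_{E_n}$. By \eqref{m3} and \eqref{d1},
\begin{equation*}
\delta_n:=\sup_{t>0}\,[R_{s(t)}(f_n-g_n)(t)]\in(0,\infty)\,.
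\end{equation*}
This number is unchanged when $(f_n,g_n)$ is replaced by $(f_n^{[\kappa]},g_n^{[\kappa]})$. We may therefore assume that $h_n:=(f_n-g_n)/\delta_n$ satisfies
\begin{equation}\label{e1}
[h_n(1)]>\frac12\,,\qquad [R_{s(t)}h_n(t)]\le1\,,\quad t>0\,.
\end{equation}

\noindent\textbf{Step~1: $\cL h_n\to0$.} By \eqref{m3}, Lemma~\ref{le4}, and Corollary~\ref{co1}, both $f_n$ and $g_n$ converge to the only element $f$ of $\cS_1$. Since $\cS_1$ is scale invariant, $f(t)=R_{1/s(t)}f(1)$. By Lemma~\ref{le6} and a diagonal process, a subsequence of $\cL h_n$ converges pointwise to a solution $u$ of \eqref{lin} along $f$ on $(0,\infty)$. By \eqref{d1} and \eqref{e1},
\begin{equation*}
|u(t,q)|+|Du(t,q)|\le\frac C{s(t)}\min\{1,(qs(t))^2\}\,.
\end{equation*}
Self-similarity gives $P(t,q)=P(1,qs(t))$, $\ell(t)=\ell(1)s(t)^\alpha$, and $M_0(f(t))=M_0(f(1))/s(t)$. It follows that $H(t)\le Cs(t)^{-\alpha}$, and so
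\begin{equation*}
\frac{H(t)}{M_0(f(t))^{1.01\alpha}}\le Cs(t)^{0.01\alpha}\,.
\end{equation*}
The right-hand side vanishes as $t\to0$, while the left-hand side is non-increasing by Proposition~\ref{pr1}. Hence $u\equiv0$.

\smallskip
\noindent\textbf{Step~2: contradiction.} Choose admissible functions $\phi^n$ with $|\langle h_n(1),\phi^n\rangle|\ge1/2$. We apply Lemma~\ref{le5} with $t=1$ and $t_0\in(0,1/2)$, and denote the resulting functions by $\phi^n_\tau$ and $\chi^n_\tau$.

By \eqref{m3} and \eqref{m4}, $\int_{1/2}^1M_{-\alpha}(f_n+g_n)\,dt$ is bounded from below. Thus $|\phi^n_{t_0}(x)|\le C|x|^2$ in $\Sigma$, with $C$ independent of $n$ and $t_0$. With $s_0:=s(t_0)$, we infer from \eqref{e1} that
\begin{equation*}
|\langle h_n(t_0),\phi^n_{t_0}\rangle|=\frac1{s_0}\left|\left\langle R_{s_0}h_n(t_0),\phi^n_{t_0}(s_0\,\cdot)\right\rangle\right|\le Cs_0\,.
\end{equation*}
We fix $t_0$ so small that $Cs_0\le1/4$.

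Next, fix $\tau\in(t_0,1)$. By \eqref{d5}, $|\phi^n_\tau(x)|+|\cF\phi^n_\tau(x)|\le C(\tau)|x|^2$ in $\Sigma$. Let $x$ range in a compact subset of $\overline\Sigma\setminus\{0\}$, and let $\eta\in(0,1)$. In the integral defining $\chi^n_\tau$, the region $y<\eta$ contributes $O(\eta^\alpha)$, because $M_{-2\alpha}$ is bounded. For $y\ge\eta$, the point $x+y$ lies at distance at least $y/\sqrt2$ from $\partial\Sigma$. By Cauchy's estimate, the contribution of this second region is Lipschitz continuous in $x$, uniformly in $n$. Hence $(\chi^n_\tau)_n$ is equicontinuous on compact subsets of $\overline\Sigma\setminus\{0\}$.

Step~1, \eqref{d3}, and Lemma~\ref{le7} now give $\langle h_n(\tau),\chi^n_\tau\rangle\to0$. By \eqref{d3} and \eqref{e1}, these quantities are dominated by $C(t_0)(1-\tau)^{-1/2}$. We conclude from \eqref{d2} that $\limsup_n|\langle h_n(1),\phi^n\rangle|\le1/4$, a contradiction.
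\end{proof}

\subsection{Convergence to the profile}\label{sec4.5}

\begin{proof}[Proof of Theorems~\ref{th2} and~\ref{th3}]
We first choose $E_*$ in terms of $\alpha$ and $B$ only, and take $E_0$ from Proposition~\ref{pr3}. Let $K$ and $E$ be as in Theorem~\ref{th3}, which includes the setting of Theorem~\ref{th2}. Consider a solution $f$ on $[0,\infty)$ and a sequence $\kappa_n\to\infty$. The coefficients associated with $f^{[\kappa_n]}$ converge locally uniformly to $(K_\alpha,E_\infty)$. Since
\begin{equation*}
\cL f^{[\kappa_n]}(0)(q)=\kappa_n\cL f(0)(q/\kappa_n)\longrightarrow q\,,
\end{equation*}
condition \eqref{m5} follows from \eqref{m2}. By Lemma~\ref{le4}, a subsequence of $f^{[\kappa_n]}$ converges to an element of $\cS_{E_\infty}$.

Solutions on $[0,\infty)$ exist for $K=K_\alpha$ and any constant $E\in[E_0,1]$. Hence $\cS_E$ is not empty, and it consists of a single solution $f_E$ by Proposition~\ref{pr3}. By scale invariance, $f_E^{[\kappa]}=f_E$ for all $\kappa>0$. The choice $\kappa=s(t)$ gives $R_{s(t)}f_E(t)=f_E(1)=:F_E$, so that $F_E$ is a profile.

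Returning to $f$, we have $R_{s(t)}f(t)=f^{[s(t)]}(1)$, and the only possible limit of a subsequence is $F_{E_\infty}$. Thus $R_{s(t)}f(t)\rightharpoonup F_{E_\infty}$. If $F$ is any profile for the constant $E$, this convergence applied to $t\mapsto R_{1/s(t+1)}F$ gives $F=F_E$.

Finally, $f_E$ is continuous in total variation, and so is $\kappa\mapsto R_\kappa F_E$. Therefore $F_E$ is the limit in total variation of the absolutely continuous measures $\eta^{-1}\int_1^{1+\eta}R_\kappa F_E\,d\kappa$ as $\eta\to0$, and is itself absolutely continuous.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
Only \eqref{rate} remains to be shown. By Lemma~\ref{le3}, Proposition~\ref{pr2} applies to $f(1+\cdot)$ and $R_{1/s(1+\cdot)}F_1$. Together with \eqref{sc}, it gives, for $t\ge2$,
\begin{equation*}
\left\|\cL\big(R_{s(t)}f(t)-F_1\big)\right\|\le Cs(t)^{\alpha/2}s(t-1)^{-0.505\alpha}\le Cs(t)^{-\alpha/200}\,,
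\end{equation*}
where $C$ also depends on $M_2(f(0))$.
\end{proof}

\appendix
\section{Bounds on the symbol}

\begin{lemma}\label{leap}
The inequalities \eqref{g} hold for all $\alpha\in(0,1/2]$.
\end{lemma}

\begin{proof}
We may assume that $\xi>0$. Let $\Psi:=\Gamma'/\Gamma$. For $\Im z>0$ and real $x$,
\begin{equation}\label{ap1}
m(z)=\exp\left(-\int_0^\alpha\Psi(-y-z)\ dy\right)\,,\qquad \Im\Psi(x-i\xi)=-\sum_{n\ge0}\frac\xi{(n+x)^2+\xi^2}\,.
\end{equation}

\noindent\textbf{Proof of \eqref{g1}.} By \eqref{ap1}, an argument of $m(1+i\xi)$ is
\begin{equation*}
\sum_{j\ge-1}\int_{j-\alpha}^j\frac\xi{y^2+\xi^2}\ dy\,.
\end{equation*}
Since $\alpha\le1/2$, the union of the intervals $(j-\alpha,j)$ is disjoint from its mirror image with respect to the origin. The sum is therefore at most $\pi/2$. Multiplication by $1+\alpha/(i\xi)$ removes the term $j=0$, so that the argument stays in $[0,\pi/2]$. Hence $\mu_1\ge0$.

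If $\Re z=1-\alpha/2$, then $|n-\alpha-z|=|2-n-z|$ for $n\in\{0,1,2\}$. The functional equation of $\Gamma$ thus gives
\begin{equation*}
|m(z)|=\left|\frac{\Gamma(2-\alpha/2-i\xi)}{\Gamma(2+\alpha/2-i\xi)}\right|\le1\,,
\end{equation*}
the last inequality being due to $\Re\Psi(x-i\xi)\ge\Psi(x)>0$ for $x\ge3/2$.

\smallskip
\noindent\textbf{Proof of \eqref{g2}.} Let $w=x-i\xi$ with $|x|\le3/2$ and $\xi\ge32$. We use Stirling's formula in the form
\begin{equation*}
\Psi(w)=\log w-\frac1{2w}+\int_0^\infty\frac{\{y\}^2-\{y\}}{(w+y)^3}\ dy\,,
\end{equation*}
where $\{y\}$ is the fractional part of $y$. The modulus of the integral is at most $1/(2\xi^2)$, and $|\log w-\log(-i\xi)|\le3/(2\xi)$. Also, $|\log(1+\alpha/(i\xi))|\le1/(2\xi)$. By \eqref{ap1}, both $m(1-\alpha+i\xi)$ and $(1+\alpha/(i\xi))m(1+i\xi)$ are therefore of the form $(-i\xi)^{-\alpha}e^\eta$ with
\begin{equation*}
|\eta|\le\frac3{2\xi}+\frac1{4\xi^2}<0.05\,.
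\end{equation*}
Their real parts are at least $\xi^{-\alpha}\left(\cos(\pi/4)-(e^{0.05}-1)\right)\ge0.65\,\xi^{-1/2}$.

\smallskip
\noindent\textbf{Proof of \eqref{g3}.} By \eqref{sym},
\begin{equation*}
\Gamma(\alpha)\mu_0(\xi)=S_\alpha(\xi):=\sum_{j\ge1}\frac{j\,c_{j+1}(\alpha)}{j^2+\xi^2}-\frac1{1+\xi^2}\,.
\end{equation*}
Consider first $\alpha=1/2$ and write $c_j=c_j(1/2)$. Integrating the expansion $\sum_{j\ge0}c_jr^j=(1-r)^{-1/2}$, we find $\sum_{j\ge1}c_j/j=2\log2$ and $\sum_{j\ge1}c_j/(j+1)=1$. Since $2c_{j+1}/j=c_j/j+c_j/(j+1)$, we obtain
\begin{equation*}
S_{1/2}(0)=\log2-\frac12>0.193\,.
\end{equation*}
By \eqref{g2}, we also have $S_{1/2}(32)\ge0.65\sqrt{\pi/32}>0.2$. For $j\ge1$, the function $y\mapsto(1+y)/(j^2+y)$ is concave on $[0,\infty)$. Thus $(1+\xi^2)(S_{1/2}(\xi)-0.193)$ is a concave function of $\xi^2$. It is positive at $\xi=0$ and at $\xi=32$, so that $S_{1/2}\ge0.193$ on $[0,32]$.

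For general $\alpha$ and $n\ge1$, we have $c_n(\alpha)/c_n(1/2)\ge2(1-\alpha)\ge2^{1-2\alpha}\ge1$, and hence $S_\alpha\ge2^{1-2\alpha}S_{1/2}$. By log-convexity, $\alpha\Gamma(\alpha)=\Gamma(1+\alpha)\le(\pi/4)^\alpha$. Since $1<\pi c_*<1.283$, we conclude that, for $\xi\le32$,
\begin{equation*}
\frac{\mu_0(\xi)}{\alpha c_*^\alpha}\ge\frac{0.386}{(\pi c_*)^\alpha}\ge\frac{0.386}{\sqrt{1.283}}>0.34\,.\qedhere
\end{equation*}
\end{proof}

\end{document}
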